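\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{Weak amenability of extensions with free kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a finitely generated free normal subgroup of a discrete group $G$. We show that the Cowling--Haagerup constant of $G$ is at most that of $G/N$. In particular, all semidirect products $F_n\rtimes F_m$, all braid groups and all fibre-type arrangement groups are weakly amenable with constant $1$. The proof constructs an approximate identity on $F_n$ which is asymptotically invariant under $\Aut(F_n)$ in the Herz--Schur norm.
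\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a discrete group. For $\varphi\colon G\to\mathbb C$, let $\|\varphi\|$ be the norm of the kernel $\varphi(x^{-1}y)$ as a Schur multiplier. The Cowling--Haagerup constant $\Lambda(G)$ is the infimum of $\sup_i\|\varphi_i\|$ over all nets of finitely supported functions converging pointwise to $1$, and $G$ is \emph{weakly amenable} if $\Lambda(G)<\infty$ \cite{CH}. Free groups have constant $1$ \cite{Ha79,dCH}. So do free products of groups with constant $1$, by Ricard and Xu \cite{RX}, and groups acting properly on finite-dimensional CAT(0) cube complexes, by Guentner and Higson \cite{GH} and Mizuta \cite{Mi}. Ozawa \cite{Oz08} proved that hyperbolic groups are weakly amenable. See \cite{Ve} for a survey.

Weak amenability passes to direct products, and to extensions with amenable quotient. It does not pass to arbitrary extensions: Haagerup \cite{Ha16} showed that $\Z^2\rtimes SL(2,\Z)$ is not weakly amenable, and Ozawa \cite{Oz12} found a general obstruction coming from amenable normal subgroups. This leaves the question whether an extension with non-abelian free kernel and weakly amenable quotient is weakly amenable. As far as we know, it was open already for the groups $F_n\rtimes F_m$.

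We answer the question positively for every kernel of finite rank, with no loss in the constant (Theorem \ref{thm:main}). This follows from a statement about the free group alone (Theorem \ref{thm:inv}). The multipliers we use are averages of functions $e^{-tL}$, where $L$ counts occurrences of randomly chosen subwords. Their norms are estimated by writing a kernel as a telescoping sum along rays and factorizing the differences. For radial multipliers this technique is found in the work of Haagerup, Steenstrup and Szwarc \cite{HSS} and of Haagerup and M\"oller \cite{HM}. Invariance comes from the action of $\Aut(F_n)$ on geodesic currents.

Section \ref{sec:results} contains the statements and the reduction to the free group. After the preparations in Sections \ref{sec:prelim} and \ref{sec:lemmas}, the multipliers are constructed in Section \ref{sec:proof}. Section \ref{sec:ex} gives examples.

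\section{The main results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $N$ be a finitely generated virtually free normal subgroup of a discrete group $G$. Then $\Lambda(G)\le\Lambda(G/N)$.
\end{theorem}

\begin{theorem}\label{thm:inv}
Let $F$ be a free group of finite rank. There are finitely supported functions $\psi_k$ on $F$ such that $\psi_k\to1$ pointwise, $\|\psi_k\|\to1$, and
\[
\|\psi_k\circ\alpha-\psi_k\|\to0\qquad\text{for every }\alpha\in\Aut(F).
\]
\end{theorem}

\begin{remark}
Equality holds in Theorem \ref{thm:main} when the extension splits, because $\Lambda$ is monotone under inclusion. By \cite{Ha16}, neither theorem holds with $\Z^2$ in place of the free group.
\end{remark}

\begin{proposition}\label{prop:reduce}
Theorem \ref{thm:inv} implies Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
The group $N$ has a characteristic free subgroup of finite index, and dividing by a finite normal subgroup does not change $\Lambda$. So we may assume that $N$ is free. Take $\psi_k$ as in Theorem \ref{thm:inv}, and write $\psi_k(x^{-1}y)=\langle V(x),W(y)\rangle$ with vectors of norm at most $\|\psi_k\|^{1/2}$. Then $\|W(yb)-V(y)\|^2\le2\|\psi_k\|-2\operatorname{Re}\psi_k(b)$. Comparing with $b=1$ gives $\|\psi_k(\cdot\,b)-\psi_k\|\to0$. Hence
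\begin{equation}\label{eq:affine}
\|\psi_k(a^{-1}\cdot\,ab)-\psi_k\|\to0\qquad(a\in G,\ b\in N).
\end{equation}

Let $Q=G/N$ be weakly amenable, with quotient map $x\mapsto\bar x$ and a section $s$. Fix a finitely supported $\varphi$ on $Q$ and $\eta>0$. As $Q$ is exact, there are non-negative unit vectors $\xi_q\in\ell^2(Q)$ and a finite set $E$ such that $\xi_q$ is supported in $qE$, and $\langle\xi_q,\xi_{q'}\rangle\ge1-\eta$ whenever $\varphi(q^{-1}q')\ne0$ \cite[Sections 5.1 and 12.4]{BO}. For $r\in Q$ put $x_r=xs(\bar x^{-1}r)$, which lies over $r$. The kernel
\[
\varphi(\bar x^{-1}\bar y)\sum_{r\in Q}\xi_{\bar x}(r)\xi_{\bar y}(r)\,\psi_k(x_r^{-1}y_r)
\]
has Schur norm at most $\|\varphi\|\|\psi_k\|$.

Compare it with $u_k(x^{-1}y)$, where $u_k(g)=\varphi(\bar g)\psi_k(gs(\bar g)^{-1})$. On the block $\bar x=q$, $\bar y=q'$ we have $x_r^{-1}y_r=a^{-1}vab$, where $v=x^{-1}ys(q^{-1}q')^{-1}$ and
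\[
a=s(q^{-1}r),\qquad b=a^{-1}s(q^{-1}q')s(q'^{-1}r).
\]
Only finitely many pairs $(a,b)$ occur in non-zero terms. By \eqref{eq:affine}, the two kernels differ by at most $\|\varphi\|(\eta+o(1))$ in Schur norm on each block, uniformly. The non-zero blocks lie on $|\operatorname{supp}\varphi|$ block diagonals. Since $\eta$ is arbitrary, $\limsup_k\|u_k\|\le\|\varphi\|$. Finally, $u_k$ has finite support and $u_k(g)\to\varphi(\bar g)$.
\end{proof}

In rank one, the Fej\'er kernels prove Theorem \ref{thm:inv}. From now on $F$ has rank $n\ge2$, and $\cA\subset\Aut(F)$ is a fixed finite symmetric set containing the identity.

\section{Preliminaries}\label{sec:prelim}

Say that a kernel $k$ has \emph{weight} $c$ if $k(p,q)=\langle a(p),b(q)\rangle$ with $\|a(p)\|^2,\|b(p)\|^2\le c(p)$. Then $\|k\|\le\sup c$. Weights add under sums and multiply under pointwise products. A positive definite kernel has its diagonal as a weight. For $\theta>0$, the kernel $u\otimes v+v\otimes u$ has weight $\theta u^2+\theta^{-1}v^2$. Consequently
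\begin{equation}\label{eq:weight}
u\otimes u-v\otimes v\quad\text{has weight}\quad\tfrac12\theta(u+v)^2+\tfrac12\theta^{-1}(u-v)^2.
\end{equation}

We use the minimax theorem in the following form. If a family of continuous affine functions on a compact convex set has a positive member at each point, then some convex combination of its members is positive everywhere.

Fix a basis of $F$, with word metric $d$, and put $\bar F=F\cup\partial F$. A \emph{line} is an ordered pair $(\xi,\omega)$ of distinct ends. A \emph{current} is an $F$-invariant positive Radon measure on the space of lines. We do not require invariance under the flip $\nu\mapsto\bar\nu$. The lines through $1$ form the space $X$ of bi-infinite reduced words, and currents are the same as finite measures on $X$ invariant under the shift $S$. Put $|\nu|=\nu(X)$. For a word $W$, let $\nu(W)$ be the measure of its cylinder. For $\delta\in\Aut(F)$, let $T_\delta$ be the Cayley tree with the action twisted by $\delta$, and $d_\delta(p,q)=d(\delta p,\delta q)$. The length of $\nu$ in $T_\delta$ is $|\delta\nu|$. The function
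\[
f(\nu)=\inf_{\delta\in\Aut(F)}|\delta\nu|
\]
is homogeneous, superadditive and invariant under $\Aut(F)$.

A \emph{type} is an ergodic current $\tau$ with $|\tau|=1$. We write $\tau_\alpha=\alpha\tau/|\alpha\tau|$, and $\nu=\int\tau\,d\beta_\nu(\tau)$ for the ergodic decomposition. We say that $\nu$ has at most $k$ types if $\beta_\nu$ is concentrated on $k$ points. Let $\tau(\omega)$ be the limit of the empirical measures along the ray to $\omega$ when this limit exists and is ergodic, and a fixed type otherwise. This is an $F$-invariant Borel function, and it gives the ergodic component of almost every line $(\xi,\omega)$. If $\nu$ has entropy zero, then $\xi$ is almost everywhere an equivariant Borel function of $\omega$. For a type of positive entropy, the conditional measures of $\xi$ given $\omega$ have no atoms. A finitely generated subgroup $A$ \emph{carries} $\nu$ if almost every line has both ends in one translate of $\partial A$.

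We need the following known results.

\begin{theorem}\label{thm:trees}
Let $A$ be free of rank $k\ge2$, and let $\overline{cv}(A)$ be the projectively compact cone of non-trivial minimal very small actions of $A$ on $\R$-trees. Let $T\in\overline{cv}(A)$.
\begin{enumerate}
\item The length of a current in a free simplicial tree extends to a continuous homogeneous pairing $\langle T,\nu\rangle$ \cite{KL09}.
\item Point stabilizers of $T$ have rank at most $k$ \cite{GL}.
\item If $\langle T,\nu\rangle=0$, then $\nu$ is supported on the dual lamination $L(T)$. If $T$ is simplicial, each line of $L(T)$ has both ends in the boundary of a vertex stabilizer \cite[Theorem 1.1 and Sections 7--8]{KL10}.
\item If $T$ does not have dense orbits, it collapses equivariantly onto a simplicial tree in $\overline{cv}(A)$ \cite{Le}.
\item If $T$ has dense orbits, there is an equivariant Borel map $\mathcal Q$ from $\partial A$ to the union of the completion and the boundary of $T$, such that $L(T)$ consists of the lines with $\mathcal Q(\xi)=\mathcal Q(\omega)$ \cite{CHL}. Fibres over boundary points are singletons, and only countably many fibres have more than two points \cite[Theorem 5.3]{CoH}, \cite[Proposition 3.4]{BR}.
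\end{enumerate}
\end{theorem}

\section{Technical lemmas}\label{sec:lemmas}

\subsection{Currents and automorphisms}

The following observation is used twice. Let $G_j$ be finite connected graphs of rank $k\ge2$, without vertices of valence one, whose number of edges tends to infinity. Suppose that their edges are labelled by letters. A \emph{natural edge} is a maximal arc whose interior vertices have valence two. There are at most $3k-3$ of them, and we assume their labels reduced. Along a subsequence, the natural edges of bounded length form a fixed labelled proper subgraph $G_0$. The others have lengths tending to infinity, and their empirical measures, in both orientations, converge to currents $\sigma_1,\dots,\sigma_m$ with $m\le6k$. If, for every $j$, a current $\nu$ is the image of a shift-invariant measure on paths in $G_j$ with reduced labels, then
\begin{equation}\label{eq:long}
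\nu=\nu_0+\textstyle\sum_ic_i\sigma_i,\qquad c_i\ge0.
\end{equation}
Here $\nu_0$ is a limit point of the part of the mass lying on $G_0$. It is supported on labels of paths in $G_0$, because the mass within bounded distance of the ends of the long edges tends to zero.

The next proof combines Whitehead's cut vertex argument \cite{Wh} with unfolding. Compare the bound of Coulbois and Hilion \cite{CoH2} for currents dual to a free action.

\begin{lemma}\label{lem:finite}
There is a constant $C_n$ such that every current with $f(\nu)=0$ has at most $C_n$ types.
\end{lemma}

\begin{proof}
We prove this by induction on $n$ for \emph{thin} currents, meaning those with arbitrarily small length in free simplicial $F$-trees with unit edges. The restriction of a thin current to a free factor is thin, and we can take $C_1=0$. If $\nu$ misses an edge of some marked graph without vertices of valence one, it is a sum of currents carried by at most $n$ proper free factors, so it has at most $nC_{n-1}$ types. Assume that this does not happen.

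Let $G$ be such a graph with a homotopy equivalence to the rose which sends edges to edges and maps almost every line without cancellation. The rose is an example. The Whitehead graph at a vertex has the directions as its vertices and the turns of positive mass as its edges. It is connected, since otherwise we could blow up the vertex to an edge missed by $\nu$.

Some Whitehead graph has a cut vertex. Indeed, let $\theta$ be the least positive mass of a turn. By thinness there is a non-constant continuous two-colouring of $\partial F$ such that the lines with ends of different colours have mass less than $\theta$. In the universal cover of $G$, only finitely many edges pointing away from a base vertex lead to both colours. Take the end of a farthest one, or the base vertex if there is none. At this vertex all directions, with at most one exception $a$, lead to a single colour, and both colours occur among them. No turn of positive mass joins the two colours, so $a$ exists and is a cut vertex.

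Now split the vertex and the edge $a$ into two copies, and distribute the other directions according to the two colours. The new graph folds onto $G$ by a homotopy equivalence and has one more edge, and almost every line lifts to it. Iterating gives graphs $G_j$ as above. The part of $\nu$ carried by the components of $G_0$ has at most $nC_{n-1}$ types. By \eqref{eq:long}, every current below the remaining part lies in the span of the $\sigma_i$. So $C_n=nC_{n-1}+6n$ works.
\end{proof}

\begin{lemma}\label{lem:sample}
One can assign to each non-zero current $\rho$, in a Borel way, a probability measure $P_\rho$ on non-zero ergodic currents, such that $P_{t\alpha\rho}=(t\alpha)_*P_\rho$ for $t>0$ and $\alpha\in\Aut(F)$, and the image of $P_\rho$ in the set of types is equivalent to $\beta_\rho$.
\end{lemma}

\begin{proof}
Let $v$ be the element of least norm in the closed convex hull of the functions $v_\delta(\tau)=|\delta\tau|^{1/2}$ in $L^2(\beta_\rho)$. Put $E=\{v=0\}$, and let $\rho_E$ be the corresponding part of $\rho$. Then $\inf_\delta\int_Ev_\delta\,d\beta_\rho=0$. By Egorov's theorem, $f(\rho_{E'})=0$ for subsets $E'\subset E$ of nearly full measure. So $\rho_E$ has at most $C_n$ types.

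Let $P_\rho$ be the average of the following two measures, omitting one if it is undefined. The first is uniform on the ergodic summands of $\rho_E$. The second is the law of $\|v\|^2v(\tau)^{-2}\tau$, where $\tau$ has law $\|v\|^{-2}v^2\beta_\rho$. Equivariance holds because $u\mapsto|\alpha\tau|^{1/2}u(\tau_\alpha)$ is a unitary from $L^2(\beta_{\alpha\rho})$ onto $L^2(\beta_\rho)$ which sends $v_\delta$ to $v_{\delta\alpha}$.
\end{proof}

Write $\delta\sim_\tau\delta'$ if, for some subgroup $A$ carrying $\tau$, the minimal $A$-subtrees of $T_\delta$ and $T_{\delta'}$ are equivariantly isometric. This is an equivalence relation: if $A$ and $A'$ carry $\tau$, then by ergodicity so does the intersection of $A$ with a conjugate of $A'$.

\begin{lemma}\label{lem:classes}
Let $\tau$ be a type of positive entropy. Then $f(\tau)$ is positive and attained, and the minimizers form finitely many $\sim_\tau$-classes.
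\end{lemma}

\begin{proof}
Let $k\ge2$ be the least rank of a subgroup carrying $\tau$. The Stallings core graphs of the carrying subgroups of rank $k$ have bounded size. For otherwise we may apply \eqref{eq:long} to lifts of $\tau$. The components of $G_0$ have rank less than $k$, so $\nu_0=0$ by ergodicity. The frequency of visits to vertices of valence at least three then tends to zero along a subsequence. The entropy is at most $\log(6k)$ times this frequency, a contradiction.

A finitely generated subgroup of $F$ is not conjugate to a proper subgroup of itself. So there is a carrying subgroup $A$ of rank $k$ which is minimal under inclusion. Let $\tau_A$ be the restriction of $\tau$ to $\partial A$, scaled so that it induces $\tau$. We claim that $\langle T,\tau_A\rangle>0$ for all $T\in\overline{cv}(A)$.

Suppose not. By Theorem \ref{thm:trees}(4) we may take $T$ simplicial or with dense orbits. In the first case a point stabilizer carries $\tau$, by (3). In the second case, positive entropy and (5) show that almost every line lies over one of countably many points. Choose a point $P$ such that the lines over $P$ through a fixed vertex have positive measure. By Poincar\'e recurrence, almost all of them have both ends in the boundary of the stabilizer of $P$. Again a point stabilizer carries $\tau$. By (2), this contradicts the choice of $A$.

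By compactness, each element of $A$ has bounded translation length on the set of trees with $\langle T,\tau_A\rangle\le1$. This set therefore contains only finitely many free simplicial trees with unit edges. Since $|\delta\tau|$ is the length of $\tau_A$ in the minimal $A$-subtree of $T_\delta$, the lemma follows.
\end{proof}

\begin{definition}
A \emph{gate} is a non-empty proper clopen subset of $\partial F$. The group $F$ acts freely on gates. A \emph{gate function} is an $F$-invariant Borel function $w(\omega,H)\ge0$ of an end and a gate, vanishing when $\omega\in H$. Put
\[
\nu(w)=\sum_{H\bmod F}\int1_H(\xi)\,w(\omega,H)\,d\nu(\xi,\omega).
\]
Two gate functions $w,w'$ are \emph{$\nu$-matched} if there is an $F$-invariant Borel function $c(\omega,H,H')\ge0$, vanishing when $\omega\in H\cup H'$, such that for almost every line $(\xi,\omega)$:
\begin{itemize}
\item $c(\omega,H,H')=0$ if $\xi\in H\triangle H'$;
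\item $\sum_{H'}c(\omega,H,H')=w(\omega,H)$ if $\xi\in H$;
\item $\sum_Hc(\omega,H,H')=w'(\omega,H')$ if $\xi\in H'$.
\end{itemize}
\end{definition}

Let $w_\delta(\omega,H)$ be $1$ if $H$ is the set of ends of a half-tree of $T_\delta$ and $\omega\notin H$, and $0$ otherwise. Then $\nu(w_\delta)=|\delta\nu|$. Fix an enumeration of $\Aut(F)$. For $\tau$ of positive entropy, let $\chi^\tau$ be the uniform distribution on the first elements of the classes of minimizers. For $\tau$ of entropy zero, let $\chi^\tau$ be the point mass at the identity. With $\tau=\tau(\omega)$, put
\[
\mathbf w(\omega,H)=\sum_\delta\chi^\tau(\delta)\frac{w_\delta(\omega,H)}{|\delta\tau|},\qquad
\mathbf w^\alpha(\omega,H)=\frac{\mathbf w(\alpha\omega,\alpha H)}{|\alpha\tau|}.
\]
Then $\tau(\mathbf w)=\tau(\mathbf w^\alpha)=1$ for every type.

\begin{lemma}\label{lem:match}
\begin{enumerate}
\item If $\nu$ has entropy zero and $\tau(w)=\tau(w')<\infty$ for $\beta_\nu$-almost every $\tau$, then $w$ and $w'$ are $\nu$-matched.
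\item $\mathbf w$ and $\mathbf w^\alpha$ are $\nu$-matched for every $\nu$ and $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assign each gate crossed by a line equivariantly to a vertex of the line. Then $w$ and $w'$ become functions on $X$ with equal integrals on almost every ergodic component. Run through $k\in\Z$, and at each step pair off as much of the remaining mass as possible by $S^k$. On each orbit one of the two remainders vanishes, so both vanish almost everywhere. This pairs gates crossed by the same line, and it depends only on $\omega$ because $\omega$ determines the line.

(2) By (1) we need only consider types of positive entropy. The map $\delta\mapsto\delta\alpha$ identifies the classes of minimizers for $\tau_\alpha$ with those for $\tau$. So it suffices to match $w_\delta$ with $w_{\delta'}$ when their trees agree on a subgroup $A$ carrying $\nu$. There are only countably many such data, so the matchings can be assembled measurably.

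The number of lifts of the forward ray of $x\in X$ to the core graph of $A$ is monotone under the shift. It is therefore constant along almost every orbit. Thus, for almost every line, $\omega\in g\partial A$ implies $\xi\in g\partial A$. For each of the finitely many cosets $gA$ with $\omega\in g\partial A$, the isometry between the translated minimal subtrees pairs gates having the same intersection with $g\partial A$. These include all the gates crossed by the line. Average these pairings over the cosets.
\end{proof}

\subsection{Trees labelled by currents}

Label the edges of a finite tree by currents, and let $\rho[p,q]$ be the sum of the labels between $p$ and $q$. For a function $\Psi$ of currents, let $\|\Psi\|_*$ be the supremum of the Schur norms of $\Psi(\rho[p,q])$ over all labelled trees. This norm is submultiplicative and invariant under $\Aut(F)$. If $L\ge0$ is linear, then $\|e^{-L}\|_*=1$.

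Below, $U_j\subset V_j$ and $W_i$ are compact open sets of lines, where $U_j$ may be empty, and $L$ and $\Delta$ are continuous and linear. Consider
\begin{align}
\Phi(\rho)&=L(\rho)+\textstyle\sum_im_i\bigl(1-e^{-\rho(W_i)}\bigr),\qquad L\ge0,\ m_i\ge0,\label{eq:Phi}\\
\Xi(\rho)&=\Delta(\rho)+\textstyle\sum_jc_j\bigl(e^{-\rho(U_j)}-e^{-\rho(V_j)}\bigr),\qquad c_j\in\R,\label{eq:Xi}
\end{align}
where $\sum m_i\nu(W_i)$ and $\sum|c_j|\nu(V_j)$ converge uniformly for $|\nu|=1$. With independent Poisson variables $N_i$ of means $m_i$,
\begin{equation}\label{eq:poisson}
e^{-\Phi(\rho)}=\E\exp\bigl(-L(\rho)-\textstyle\sum_iN_i\rho(W_i)\bigr).
\end{equation}
Given numbers $\theta_j\in(0,1]$ taking finitely many values, put
\[
\Err(\nu,\rho)=|\Delta(\nu)|+\sum_j|c_j|\Bigl(\theta_j\nu(U_j)e^{-\rho(U_j)}+\theta_j^{-1}\nu(V_j\setminus U_j)e^{-\rho(V_j)}\Bigr).
\]
For an increasing piecewise linear curve of currents starting at $0$, we call $\int_0^t\Err(\rho'(u),\rho(u))\,du$ the \emph{accumulated error}.

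\begin{lemma}\label{lem:hankel}
Suppose that $L$ is strictly positive, and that along every such curve the accumulated error is at most $\eps e^{\Phi(\rho(t))/3}$. Then $\|\Xi e^{-\Phi}\|_*\le25\eps$.
\end{lemma}

\begin{proof}
Attach to the tree a ray with a constant non-zero label, and regard the edges as unit intervals. Write $p\le m$ if $m$ lies on the ray from $p$ to infinity. Let $\nu$ be the label at $m$, and put $\rho_p=\rho[p,m]$. The accumulated error bounds $|\Xi|$, so $\Xi e^{-\Phi}$ vanishes at infinity. Therefore
\begin{equation}\label{eq:telescope}
(\Xi e^{-\Phi})(\rho[p,q])=2\int_{m\ge p,q}\bigl[(\Xi\,\partial_\nu\Phi-\partial_\nu\Xi)e^{-\Phi}\bigr](\rho_p+\rho_q)\,dm.
\end{equation}
It suffices to find weights for the integrand and integrate them along the ray from $p$. Along this ray let $\phi=\Phi(2\rho_p)$, and let $A\le\eps e^{\phi/3}$ be the accumulated error of the curve $2\rho_p$. Put $x_j=e^{-\rho_p(U_j)}$, $y_j=e^{-\rho_p(V_j)}$ and $Z=\sum|c_j|\theta_j^{-1}(x_j^2-y_j^2)$. Differentiation gives
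\[
2\sum|c_j|\theta_j^{-1}\nu(U_j)(x_j^2-y_j^2)\le A'-Z',\qquad 0\le Z\le A,\qquad\sum|c_j|\theta_j(1-x_j^2)\le A.
\]

The kernel $\Xi(\rho_p+\rho_q)$ equals
\[
\Xi(\rho_p)+\Xi(\rho_q)+\sum c_j\bigl[(1-x_j)\otimes(1-x_j)-(1-y_j)\otimes(1-y_j)\bigr].
\]
By \eqref{eq:weight} and $(x_j-y_j)^2\le x_j^2-y_j^2$, it has weight $\eps+\eps^{-1}\Xi(\rho_p)^2+5A\le7\eps e^{2\phi/3}$. The kernel $(e^{-\Phi}\partial_\nu\Phi)(\rho_p+\rho_q)$ is positive definite with diagonal $e^{-\phi}\phi'/2$. So the first term of \eqref{eq:telescope} contributes at most $7\eps\int e^{-\phi/3}\phi'=21\eps$.

Next,
\[
-\partial_\nu\Xi(\rho_p+\rho_q)=-\Delta(\nu)+\sum c_j\bigl[\nu(U_j)(x_j\otimes x_j-y_j\otimes y_j)-\nu(V_j\setminus U_j)\,y_j\otimes y_j\bigr]
\]
has weight $A'+(A'-Z')/4$, by \eqref{eq:weight}. Integration by parts gives $\int e^{-\phi}Z'\ge0$ and $\int e^{-\phi}A'=\int Ae^{-\phi}\phi'\le3\eps/2$. So the second term contributes at most $4\eps$.
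\end{proof}

\subsection{Local kernels}

\begin{definition}
A \emph{local kernel} is a function of $\omega\in\partial F$ and $p,q\in F$ with a representation
\[
E(\omega;p,q)=\sum_{i=1}^r\sum_{h\in F}\phi_i(h\omega)\bigl(a_i(hp)-a_i(hq)\bigr)^2.
\]
Here $a_i\colon\bar F\to\R$ is locally constant, and $\phi_i\colon\partial F\to\R$ is bounded, Borel, and zero wherever $a_i\ne0$. The representation is \emph{positive} if all $\phi_i\ge0$, and \emph{continuous} if all $\phi_i$ are locally constant. Its \emph{mass} at $\nu$ is $\sum_i\int|\phi_i(\omega)|a_i(\xi)^2\,d\nu(\xi,\omega)$. Let $\kappa_\nu(E)$ be the infimum of the masses of all representations.
\end{definition}

The seminorms $\kappa_\nu$ increase with $\nu$, and $\kappa_\nu(E\circ\alpha)=\kappa_{\alpha\nu}(E)$. Local kernels may be multiplied by bounded $F$-invariant Borel functions of $\omega$, so we can treat different sets of types separately. By polarization, a term with coefficient $\phi$ which is bilinear in two functions $a,b$ has $\kappa_\nu=0$ as soon as $(\phi,a)$ has mass zero. In particular, $\kappa_\nu$ does not see a change of $a_i$ by a function of mass zero.

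A bounded gate function $w$ supported on finitely many orbits of gates defines a local kernel $K_w=\sum_Hw(\omega,H)(1_H(p)-1_H(q))^2$. Here the gates are extended equivariantly to clopen subsets of $\bar F$, and the choice does not affect $\kappa_\nu$. We may take $K_{w_\delta}=d_\delta$.

A \emph{local function} is a function $L\colon F\to\R$ with $L(1)=0$ and $L(g^{-1})=L(g)$, such that, for reduced products, $L(uv)-L(u)-L(v)$ depends only on boundedly many letters at the junction. We write $L(p,q)=L(p^{-1}q)$ and, for large $r$,
\[
L(\nu)=\int_X\bigl(L(x_{-r}\cdots x_1)-L(x_{-r}\cdots x_0)\bigr)\,d\nu(x).
\]
By bounded cancellation, $L\circ\alpha$ is a local function, and $(L\circ\alpha)(\nu)=L(\alpha\nu)$. For a compact open set $U$ of lines, the functional $(\nu+\bar\nu)(U)$ comes from a local function which counts subwords.

Given $\omega$, write $p\le m$ if $m$ is on the ray from $p$ to $\omega$. Let $m^+$ be the vertex after $m$, and let $p\wedge q$ be the first common vertex of two rays. Let $E(\omega;p,q)$ be symmetric, $F$-invariant and zero on the diagonal. An \emph{extension} of $E$ is an equivariant family of symmetric kernels $E_m(p,q)$ on $\{p,q\le m\}$ such that:
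\begin{itemize}
\item $E_m(p,q)=E(p,q)$ when $m=p\wedge q$;
\item $E_m(p,p)+E_m(q,q)=2E_m(p,q)$ when $m$ is far enough above $p\wedge q$;
\item the \emph{generator} $G_m=E_{m^+}-E_m$ is bounded and Borel in $\omega$, and depends on $p,q$ only through boundedly many edges below $m$.
\end{itemize}
Thus $G_m$ is also defined on ends below $m$. Local kernels and local functions have the \emph{standard} extension, with $E_m(p,q)=E(p,m)+E(q,m)$ for $m\ne p\wedge q$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item A kernel $E$ with an extension is local. It has a continuous representation if the generator is locally constant in $\omega$. If $G_1(\omega;\cdot,\cdot)$ has a bounded Borel weight $c(\cdot,\omega)$ on the ends below $1$, depending on boundedly many letters, then $\kappa_\nu(E)\le\frac12\int_Xc\,d\nu$.
\item If $E$ has a continuous representation, then $\kappa_\nu(E)$ can be computed using continuous representations.
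\item If $w,w'$ are $\nu$-matched, then $\kappa_\nu(K_w-K_{w'})=0$.
\item If $\nu$ has entropy zero and $L$ is a local function, then $\kappa_\nu\bigl(L-L(\tau(\omega))\,d\bigr)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $G_m$ by zero to $F\times F$. Telescoping gives
\[
2E(p,q)=\sum_m\bigl(G_m(p,p)+G_m(q,q)-2G_m(p,q)\bigr).
\]
Now $G_1$ is a finite symmetric matrix depending on $\omega$, and writing it as a signed sum of squares gives a representation. If $G_1(p,q)=\langle a(p),b(q)\rangle$ on the ends, it is there the difference of the Gram kernels of $(a+b)/2$ and $(a-b)/2$, whose diagonals add up to at most $c$. Uniform approximation reduces the estimate to finitely many matrices. Terms vanishing on pairs of ends have a finitely supported factor, so they have $\kappa_\nu=0$.

(2) Take a Borel representation. Approximate its coefficients by locally constant ones, boundedly and almost everywhere for a quasi-invariant measure dominating the distribution of $\omega$. This gives continuous representations of kernels $E^{(k)}$, whose masses converge to the given mass. The standard generator of $E-E^{(k)}$ is a matrix of fixed size, is locally constant in $\omega$, and tends to zero boundedly almost everywhere. By the formula in (1), the difference has a continuous representation of small mass.

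(3) Truncate the matching to a bounded function on finitely many orbits of pairs. The paired terms have $\kappa_\nu=0$, since $1_H-1_{H'}$ has mass zero. The mass of the remainder tends to zero by monotone convergence.

(4) Write $\xi=\xi(\omega)$. Give the edge $(m,m^+)$ the length $\frac12G_m(\xi,\xi)$ if $\xi\le m$, and length $0$ otherwise, using the standard generator of $L$. Let $K$ be the resulting signed path length. The generator of $L-K$ vanishes at $(\xi,\xi)$, so it has weights which are arbitrarily small at $\xi$. Thus $\kappa_\nu(L-K)=0$. Moreover $K=K_w-K_{w'}$, with $\tau(w)-\tau(w')=L(\tau)$. Apply (3) and Lemma \ref{lem:match}(1) to compare $w$ and $w'$ with multiples of $w_{\id}$.
\end{proof}

\begin{lemma}\label{lem:window}
Let $V=(V_1,\dots,V_r)$ be local functions and let $h\in C^1(\R^r)$. With $v=V(\tau(\omega))$, put
\[
T_h=h(v)\,d+\sum_k\partial_kh(v)\,(V_k-v_kd).
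\]
For every $\nu$, the kernel $T_h$ is a $\kappa_\nu$-limit of local functions.
\end{lemma}

\begin{proof}
By approximation in $C^1$ on a compact set, we may assume that $h$ is a polynomial. Let $D_N(g)$ be the sum of $h(V(u)/N)$ over all occurrences of subwords $u$ of length $N$ in $g$. This is a local function.

For $p\le m$, let $p_i$ be the vertex at distance $i$ from $m$ towards $p$. Let $V_m$ be the standard extension of $V$, with generator $G^V$. Extend $D_N$ by
\[
D_N(p,m)+D_N(q,m)+\sum_{i+j=N,\ i,j\ge1}h\bigl(V_m(p_i,q_j)/N\bigr),
\]
summing over the available $i,j$. On ends $p,q$, the generator is
\begin{multline*}
h\Bigl(\frac{V(p_{N-1},m^+)}N\Bigr)+h\Bigl(\frac{V(q_{N-1},m^+)}N\Bigr)\\
+\sum_{i+j=N-2}\Bigl[h\Bigl(\frac{V_{m^+}(p_i,q_j)}N\Bigr)-h\Bigl(\frac{V_m(p_{i+1},q_{j+1})}N\Bigr)\Bigr].
\end{multline*}
We estimate it in the Banach algebra of Schur multipliers. Both arguments in the bracket equal $Y_{ij}+O(1/N)$, where $Y_{ij}=(V(p_i,m)+V(q_j,m))/N$ is bounded. Except for boundedly many pairs $(i,j)$, their difference is $(G^V-u_i(p)-u_j(q))/N$, where $u_i(p)=V(p_{i+1},m)-V(p_i,m)$. So the sum equals
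\[
\frac1N\sum_{i+j=N-2}\nabla h(Y_{ij})\cdot\bigl(G^V-u_i(p)-u_j(q)\bigr)+O(1/N).
\]
In particular the generator has norm $O(1)$.

Call $p$ good if $|V(p_i,m)-iv|\le\theta N$ for all $i\le N$. On pairs of good ends, $Y_{ij}=v+O(\theta)$. There the generator is $2h(v)+\nabla h(v)\cdot(G^V-2v)+O(\theta+1/N)$, and the main term is the generator of $T_h$. Splitting off the bad rows and columns, we see that the difference of the generators has weight $O(\theta+1/N+\theta^{-1}1_{\mathrm{bad}})$. By the ergodic theorem, the measure of the bad set tends to zero as $N\to\infty$. Lemma \ref{lem:local}(1) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:perturb}
Let $B$ and $E$ have continuous representations, that of $B$ being positive, and let $0<\eps<1/2$. Suppose that at every non-zero current, the mass of $E$ is less than $\eps$ times the mass of $B$. Then, for fixed $\omega$ and all small $t>0$,
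\[
\|e^{-t(B+E)}-e^{-tB}\|\le10\eps.
\]
\end{lemma}

\begin{proof}
Let $|z|\le1/(2\eps)$. Each translate of a function $a_i$ with non-zero coefficient is supported below a vertex at bounded distance from the region where it varies. Grouping the terms by these vertices gives
\[
(B+zE)(p,q)=\sum_mJ_m\bigl(a_m(p)-a_m(q),\,a_m(p)-a_m(q)\bigr).
\]
Here the real vectors $a_m(p)$ are uniformly bounded, vanish unless $p\le m$, and depend on boundedly many edges near $m$. The bilinear form $J_m$ is diagonal with entries $1$ and $\pm z$. Put
\[
c_m(p)=|J_m|(a_m(p),a_m(p)),\qquad s_m(p)=\sum_{p\le h<m}J_h(a_h(p),a_h(p)).
\]
Up to bounded errors, the contributions of $B$ and $E$ to $\sum_hc_h(p)$ are Birkhoff sums of continuous functions on $X$. Their integrals are the mass of $B$ and $|z|$ times the mass of $E$. A continuous function with negative integral for every invariant probability measure has Birkhoff sums bounded above. Hence
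\[
\operatorname{Re}s_m(p)\ge\tfrac13\sum_{p\le h<m}c_h(p)-O(1),
\]
and the right side tends to infinity along the ray.

For $p,q\le m$ put
\[
E_m(p,q)=s_m(p)+s_m(q)+\sum_{h\ge m}J_h\bigl(a_h(p)-a_h(q),a_h(p)-a_h(q)\bigr).
\]
The last sum has boundedly many non-zero terms, and hence bounded Schur norm. We have $E_{p\wedge q}=B+zE$, and
\[
e^{-t(B+zE)(p,q)}=\sum_{m\ge p,q}e^{-tE_m(p,q)}\bigl(1-e^{-2tJ_m(a_m(p),a_m(q))}\bigr).
\]
The $m$-th term has weight $e^{O(t)}\,2tc_m(p)\,e^{-2t\operatorname{Re}s_m(p)}$. These weights add up to at most $3+o(1)$ as $t\to0$, uniformly in $p$ and $z$. Since $e^{-tB}$ is positive definite, $\|e^{-t(B+zE)}-e^{-tB}\|\le5$ for small $t$. Now apply the Schwarz lemma on finite subsets of $F$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

The multipliers are built from two ingredients. The first is a random length function which is almost invariant on currents. The second is a correction which lets us pass from currents to words.

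\begin{proposition}\label{prop:P}
For every $\eps>0$ there is a random local function $P$, taking finitely many values and strictly positive on non-zero currents, such that $\Psi(\rho)=\E e^{-P(\rho)}$ satisfies $\|\Psi\circ\alpha-\Psi\|_*\le\eps$ for all $\alpha\in\cA$.
\end{proposition}

A \emph{labelling} assigns to each edge $e$ of the Cayley tree a current $\ell_e(\omega)$ of mass one, equivariantly and locally constantly in $\omega$. For a local function $L$, put $L^\ell(p,q)=\sum_{e\subset[p,q]}L(\ell_e)$.

\begin{proposition}\label{prop:D}
Let $\mathcal L$ be a finite set of local functions, and let $c,\eps>0$. There are a local function $D$, a kernel $B_0$ with a positive continuous representation, and a labelling $\ell$, with the following property. The kernels
\[
D\circ\alpha-B_0\quad(\alpha\in\cA),\qquad L-L^\ell\quad(L\in\mathcal L)
\]
have continuous representations whose total mass, at every non-zero current, is less than $\eps$ times the mass of $B_0+cd$.
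\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Take $P$ from Proposition \ref{prop:P}, and choose $c>0$ such that $P(\alpha\nu)\ge2c|\nu|$ for all $\alpha\in\cA$ and all values of $P$. Apply Proposition \ref{prop:D} to the values of the functions $P\circ\alpha$. Put
\[
\psi_t=\E\,e^{-t(P+D)}.
\]
Fix $\omega$. Then
\[
(P+D)\circ\alpha=\bigl[(P\circ\alpha)^\ell-cd\bigr]+B+E,
\]
where $B=B_0+cd$ and $E$ satisfy the hypothesis of Lemma \ref{lem:perturb}. The bracket is a path length with non-negative edge lengths, so the corresponding exponential is positive definite. For small $t$ we obtain
\[
\Bigl\|\psi_t\circ\alpha-e^{-tB_0}\,(\Psi\circ\alpha)\Bigl(t\sum_{e\subset[p,q]}\ell_e\Bigr)\Bigr\|\le10\eps\qquad(\alpha\in\cA).
\]
As $e^{-tB_0}$ is positive definite, $\|\psi_t\|\le1+10\eps$ and $\|\psi_t\circ\alpha-\psi_t\|\le21\eps$. Also $\psi_t\to1$ pointwise as $t\to0$.

The edge lengths of $P^\ell-2cd$ are still non-negative, so $\psi_te^{tcd}$ is a bounded multiplier. The function $e^{-tcd}$ is a norm limit of finitely supported functions \cite{dCH}. Hence so is $\psi_t$. Let $\eps\to0$ and let $\cA$ exhaust $\Aut(F)$.
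\end{proof}

It remains to prove the two propositions.

\subsection{The correction}

\begin{proof}[Proof of Proposition \ref{prop:D}]
We can take convex combinations of the data, and the masses of continuous representations are continuous and linear in the current. By minimax, it suffices to obtain the inequality at one given current $\nu\ne0$. By Lemma \ref{lem:local}(2), we need only estimate $\kappa_\nu$. We may also let the labels and the non-negative coefficients of $B_0$ be Borel in $\omega$, and approximate them in $L^1$ afterwards.

Put $\gamma=\int f\,d\beta_\nu$. If $\gamma=0$, then $\nu$ has entropy zero by Lemma \ref{lem:classes}. Take $D=B_0=0$ and $\ell_e=\tau(\omega)$, and use Lemma \ref{lem:local}(4).

Suppose that $\gamma>0$. It is enough to find $D$, and $B_0$ of mass at least $\gamma$, with $\sum_\alpha\kappa_\nu(D\circ\alpha-B_0)<\eps\gamma/2$. Indeed, we can then choose any labelling and multiply $D$ and $B_0$ by a large constant.

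Let $\Gamma\subset\Aut(F)$ be a finite set containing the identity, and put $f_\Gamma(\mu)=\min_{\delta\in\Gamma}|\delta\mu|$. Let $\chi^\tau_\Gamma=\chi^\tau$ if $\tau$ has positive entropy and $\chi^\tau$ is supported in $\Gamma$. Otherwise let $\chi^\tau_\Gamma$ be the point mass at the first minimizer in $\Gamma$. Put
\[
B_0=\sum_{\delta\in\Gamma}\chi_\Gamma^{\tau(\omega)}(\delta)\,d_\delta.
\]
Its mass is at least $\gamma$. To estimate $\kappa_\nu(B_0\circ\alpha-B_0)$, divide the types into three sets.
\begin{itemize}
\item The types of entropy zero contribute at most $\int|f_\Gamma(\alpha\tau)-f_\Gamma(\tau)|\,d\beta_\nu$, by Lemma \ref{lem:local}(4).
\item The types of positive entropy for which $\Gamma$ supports $\chi^\tau$ and $\chi^{\tau_\alpha}$ contribute nothing, by Lemmas \ref{lem:match}(2) and \ref{lem:local}(3).
\item The remaining types contribute at most the integral of $1+|\alpha\tau|$ over them.
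\end{itemize}
Thus $\kappa_\nu(B_0\circ\alpha-B_0)\to0$ as $\Gamma$ increases to $\Aut(F)$.

Fix a large $\Gamma$, and put $\nu'=\sum_{\alpha\in\cA}\alpha\nu$. It remains to approximate $B_0$ in $\kappa_{\nu'}$ by local functions. The distribution $\chi_\Gamma^\tau$ depends only on $\tau+\bar\tau$. So we can approximate its values in $\beta_{\nu'}$-measure by $\chi_\delta(V(\tau))$, where the $\chi_\delta$ are smooth and strictly positive, and $V$ is a finite list of local functions. Include the $d_\delta$ in this list, with coordinates $v_\delta$, and put
\[
h(v)=-\frac1k\log\sum_{\delta\in\Gamma}\chi_\delta(v)e^{-kv_\delta}.
\]
As $k\to\infty$, the coefficients of $T_h$ converge boundedly and pointwise. The limit is the average of the $d_\delta$ over the minimizers in $\Gamma$, with weights proportional to $\chi_\delta(v)$. This is close to $B_0$ in $\kappa_{\nu'}$, and Lemma \ref{lem:window} applies.
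\end{proof}

\subsection{An almost invariant density}

We shall select a long word $W$ at a rate of order $|W|^{\eps-2}$. The rate must be adjusted, because an automorphism can stretch different parts of $W$ by different factors. We first find the adjustment on the limits of long words.

For an interval $I$, let $\mathcal P(I)$ be the compact metrizable space of measures on $I\times X$ whose first marginal is Lebesgue measure. A \emph{path} is an element $\pi=dt\otimes\pi_t$ whose fibres $\pi_t$ are currents. Paths form a closed subset. Put $\pi(J)=\int_J\pi_t\,dt$. The number of types on an unbounded interval is the supremum of the numbers on its bounded subintervals. Let $\pi_{[p,q]}$ be the restriction of $\pi$ to $[p,q]$, rescaled to $[0,1]$.

For a path on $[0,1]$, put $|\alpha\pi|=\int|\alpha\pi_t|\,dt$. Let $\alpha\cdot\pi$ be obtained by applying $\alpha$ to the fibres, reparametrizing by mass, and rescaling to $[0,1]$. This is a continuous action.

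Fix $0<\eps<1/2$. For paths on $\R$, put $(Z_{k,s}\pi)_t=\pi_{s+2^kt}$. Let $\mathcal M$ be the compact convex set of probability measures $\lambda$ on these paths such that
\begin{equation}\label{eq:zoom}
(Z_{k,s})_*\lambda\le2^{k(1-\eps)}\lambda\qquad(k,s\in\Z,\ k\ge0,\ |s|<2^k).
\end{equation}
We use the two regions
\[
R_0=\{0<p<\tfrac14,\ \tfrac14<q-p<\tfrac12\},\qquad R_1=\{p<-2,\ q>2\}.
\]
In the rest of this section, $C$ denotes constants depending only on $\cA$.

\begin{lemma}\label{lem:density}
For every $\lambda\in\mathcal M$ there is a finite Borel function $M(\pi;\tau,\tau')\ge0$ of a path on $[0,1]$ and two types, with the following properties.
\begin{enumerate}
\item For $\alpha\in\cA$, the function
\[
M^\alpha(\pi;\tau,\tau')=|\alpha\pi|^{\eps-2}|\alpha\tau||\alpha\tau'|\,M(\alpha\cdot\pi;\tau_\alpha,\tau'_\alpha)
\]
lies between $C^{-\eps}M$ and $C^\eps M$.
\item The integral of $\iint M(\pi_{[p,q]};\tau,\tau')\,d\beta_{\pi_p}(\tau)\,d\beta_{\pi_q}(\tau')$ over $(p,q)\in R_0$ is bounded uniformly over paths $\pi$ on $\R$.
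\item Its integral over $R_1$ is positive with positive $\lambda$-probability.
\end{enumerate}
\end{lemma}

\begin{proof}
All intervals $[p,q]$ with $(p,q)\in R_0$ contain $1/4$ and have comparable lengths.

\emph{Case 1: for some $N$, the paths with at most $N$ types have positive measure.} Let $\beta=\beta_{\pi([0,1])}$. Put $M=(\beta\{\tau\}\beta\{\tau'\})^{\eps-1}$ if $\pi$ has at most $N$ types and $\tau,\tau'$ are among them, and $M=0$ otherwise. Properties (1) and (3) are immediate. For (2), bound the two atoms below by their masses on $[p,1/4]$ and $[1/4,q]$. At most $N$ types contribute on each side, and each contributes a bounded multiple of $\int_0^1u^{\eps-1}du$.

\emph{Case 2: almost every path has infinitely many types.} We claim that it then has infinitely many on every half-line. Let $\zeta(\pi)$ be the supremum of the $y$ such that there are at most $N$ types on $(-\infty,y]$. Then $\zeta(Z_{k,s}\pi)=2^{-k}(\zeta(\pi)-s)$. For an integer $r\ge1$, \eqref{eq:zoom} gives
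\[
\lambda\{|\zeta|<r\}\le2^{k(1-\eps)}\lambda\{|2^k\zeta+s|<r\}.
\]
There are about $2^k/r$ disjoint events of the form on the right. Letting $k\to\infty$ shows that $\zeta$ is almost surely not finite. The same holds for right half-lines, and the claim follows.

\emph{Definition of $M$.} Consider a path on $[p,q]$. Write $f[a,b]=f(\pi([a,b]))$ and $R=f[p,q]$. If $R=0$, put $M=0$. Otherwise, for $y\in[p,q]$ and $0<r<f[p,y]$, let
\[
a=\sup\{a'\le y:f[a',y]\ge r\}.
\]
Let $\mu=l(\mu_1+\dots+\mu_k)$, where $k\ge0$ and $l\ge1$ have fixed geometric distributions, the $\mu_i$ have law $P_{\pi([a,y])}$, and all these are independent. Put
\[
h(\tau)=r^{-1}\inf\{|\delta\tau|:|\delta\mu|\le r\},
\]
with $h=0$ if there is no such $\delta$. Each realization of $h$ is bounded on types. Define
\begin{align*}
k(y,r;q,\tau)&=\E\Bigl[h(\tau)\exp\Bigl(-\int h\,d\beta_{\pi([y,q])}\Bigr)\Bigr],\\
K(y)&=\frac1R\int_0^{f[p,y]}k(y,r;q,\tau)\,dr,\\
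g^+(\tau)&=\frac1R\inf_{z\in[p,q],\ \delta,\delta'}\Bigl(\int_p^zK(y)|\delta\pi_y|\,dy+\int_z^qK(y)|\delta'\pi_y|\,dy\Bigr).
\end{align*}
Define $g^-$ in the same way with the interval reversed. On $[0,1]$ put $M=R^\eps g^-(\tau)g^+(\tau')$, replacing infinite values by $0$.

These formulas also make sense for any non-zero ergodic current $\tau$, and for the current-valued measure $\pi_t\,dt$ in any parametrization. By Lemma \ref{lem:sample}, $g^\pm$ is invariant under reparametrization and under $\Aut(F)$. It is homogeneous of degree $1$ in $\tau$ and of degree $-1$ in the current-valued measure. Hence $M^\alpha=M$, which gives (1).

\emph{Proof of (2).} For a path on $\R$, the function $k(y,r;q,\tau)$ does not depend on $p$ where it is defined. Differentiating the exponential in $q$ gives
\begin{equation}\label{eq:subprob}
\int_y^\infty\!\!\int k(y,r;q,\tau)\,d\beta_{\pi_q}(\tau)\,dq\le1.
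\end{equation}
Consider the pairs in $R_0$ with $2^{-i-1}<R\le2^{-i}$. By exhaustion we may assume that $p_0\le p<q\le q_0$, where $f[p_0,1/4]\le2^{-i}$ and $f[1/4,q_0]\le2^{-i}$. Take $z=1/4$, and choose $\delta,\delta'$ giving these two intervals length at most $2^{1-i}$. Together they define a measure $\vartheta$ on $[p_0,q_0]$ of mass at most $2^{2-i}$. With $k=0$ where it is undefined,
\[
g^+(\tau)\le2^{2i+2}\int_{p_0}^q\int_0^{2^{-i}}k(y,r;q,\tau)\,dr\,d\vartheta(y).
\]
The right side is independent of $p$, and by \eqref{eq:subprob} its integral in $(q,\tau)$ is at most $16$. The same applies to $g^-$. So these pairs contribute $O(2^{-i\eps})$, which is summable over $i\ge0$.

\emph{Proof of (3).} Take a path with infinitely many types on every half-line, and let $N=C_n+1$. Choose consecutive compact intervals
\[
J,\ J_0,\ I_1,\ J_1,\ I_2,\ \dots,\ J_{N-1},\ I_N
\]
in $(2,\infty)$, each of which is a union of two adjacent intervals with more than $N$ types. Sample $(q_i,\tau_i)$ independently from the measures $dq\,d\beta_{\pi_q}$ on the $I_i$. With positive probability the $\tau_i$ are distinct, and then $f(\tau_1+\dots+\tau_N)>0$ by Lemma \ref{lem:finite}. So for some $j$, with positive probability,
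\begin{equation}\label{eq:pivot}
f(\tau_1+\dots+\tau_{j-1})=0<f(\tau_1+\dots+\tau_j).
\end{equation}
Fix a value $(q,\tau)$ of $(q_j,\tau_j)$ for which this event has positive conditional probability. We show that $g^+(\tau)>0$ for every $p\le0$.

Let $y\in J_{j-1}$ and $f[\min J_0,y]<r<f[p,y]$. This range of $r$ is non-empty, because $f(\pi(J))>0$. The interval $[a,y]$ contains $I_1,\dots,I_{j-1}$. By Lemma \ref{lem:sample} and \eqref{eq:pivot}, with positive probability $\mu'=\mu_1+\dots+\mu_{j-1}$ satisfies $f(\mu')=0<f(\mu'+\tau)$. For $\mu=l\mu'$ we then have
\[
rh(\tau)\ge f(\mu'+\tau)-r/l,
\]
which is positive for large $l$. Thus $K>0$ on $J_{j-1}$. For every $z$, one of the two halves of $J_{j-1}$ lies on one side of $z$. The current $\int\min(K,1)\pi_y\,dy$ over that half has more than $C_n$ types, so $f$ is positive on it. Hence $g^+(\tau)>0$. The same argument applies to $g^-$, and (3) follows.
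\end{proof}

\subsection{The random length function}

\begin{lemma}\label{lem:levy}
There is a function $\Phi_\infty$ of the form \eqref{eq:Phi}, with $L=0$, having the following properties.
\begin{enumerate}
\item For some $c_0>0$, the cylinder of every sufficiently long word $W$ occurs with coefficient at least $c_0|W|^{\eps-2}$.
\item For $\alpha\in\cA$, the difference $\Phi_\infty-\Phi_\infty\circ\alpha$ has the form \eqref{eq:Xi} with $\Delta=0$. After omitting finitely many terms,
\[
\Err(\nu,\rho)\le C\eps\,\partial_\nu\Phi_\infty(\rho)\qquad\text{for all }\nu,\rho.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: profiles.} A \emph{profile} is a Borel function $z(\pi;\xi,H;\eta,K)$ of a path on $[0,1]$, two ends and two gates. It vanishes unless $\xi\notin H$ and $\eta\notin K$, and it is $F$-invariant in $(\xi,H)$ and in $(\eta,K)$ separately. We call it \emph{continuous} if it is continuous in $(\pi,\xi,\eta)$ and supported on finitely many orbits of gates. Put
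\[
z^\alpha(\pi;\xi,H;\eta,K)=|\alpha\pi|^{\eps-2}z(\alpha\cdot\pi;\alpha\xi,\alpha H;\alpha\eta,\alpha K).
\]
For a path on $\R$, put
\[
z[\pi;p,q]=\sum_{H,K}\iint1_{H\times K}(\xi',\eta')\,z(\pi_{[p,q]};\xi,H;\eta,K)\,d\pi_p(\xi',\xi)\,d\pi_q(\eta,\eta'),
\]
where $H$ and $K$ run through representatives of the orbits.

A \emph{swap} is a function $c(\pi;\xi,H,H';\eta,K,K')\ge0$ of the same kind, with pairs of gates in place of gates. Let $\partial c$ be the profile obtained by summing over $H',K'$, minus the profile obtained by summing over $H,K$. Define $c_\theta[\pi;p,q]$ like $z[\pi;p,q]$, summing over orbits of pairs and replacing $1_{H\times K}$ by
\[
\theta\,(1_{H\times K}+1_{H'\times K'})+\theta^{-1}\,|1_{H\times K}-1_{H'\times K'}|.
\]

Choose $C_1$ so that $|M^\alpha-M|\le C_1\eps M$ in Lemma \ref{lem:density}. A \emph{scheme} consists of a continuous profile $z\ge0$ and, for each $\alpha\in\cA$, a finite decomposition into continuous objects
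\begin{equation}\label{eq:scheme}
z-z^\alpha=y+u+\textstyle\sum_i\partial c_i,\qquad|y|\le C_1\eps z,
\end{equation}
together with numbers $\theta_i\in(0,1]$. It defines two continuous functions on paths:
\begin{align*}
e(\pi)&=4\sum_{\alpha\in\cA}\iint_{R_0}(q-p)^{\eps-2}\Bigl(|u|+\sum_i(c_i)_{\theta_i}\Bigr)[\pi;p,q]\,dp\,dq,\\
b(\pi)&=\frac12\iint_{R_1}(q-p)^{-4}\,z[\pi;p,q]\,dp\,dq.
\end{align*}

\emph{Step 2: a good scheme.} We claim that some scheme satisfies
\begin{equation}\label{eq:good}
\int e\,d\lambda<\eps\int b\,d\lambda\qquad\text{for all }\lambda\in\mathcal M.
\end{equation}
Schemes can be added and multiplied by positive scalars. Under addition $b$ is additive and $e$ is subadditive. So by minimax it suffices to treat one $\lambda$.

Take $M$ from Lemma \ref{lem:density}, and put
\[
z_0=M\bigl(\pi;\tau(\xi),\overline{\tau(\eta)}\bigr)\,\mathbf w(\xi,H)\,\mathbf w(\eta,K).
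\]
Let $\sigma$ be the measure on the arguments of a profile defined by $\int z\,d\sigma=\int\!\iint_{R_0}z[\pi;p,q]\,dp\,dq\,d\lambda$. Then $z_0^\alpha=M^\alpha\,\mathbf w^\alpha\otimes\mathbf w^\alpha$ almost everywhere. Both $z_0$ and $z_0^\alpha$ are $\sigma$-integrable, and the value of $\int b\,d\lambda$ for $z_0$ is positive.

Apply Lemma \ref{lem:match}(2) to the current $\int\pi([0,1])\,d\lambda$ and to its flip, obtaining matchings $c^-$ and $c^+$. Then, $\sigma$-almost everywhere,
\[
z_0-z_0^\alpha=(M-M^\alpha)\,\mathbf w\otimes\mathbf w+\partial(M^\alpha\,c^-\otimes c^+).
\]
The first term is bounded by $C_1\eps z_0$. For the swap in the second term, the part of $\int e\,d\lambda$ containing $\theta^{-1}$ vanishes, and the rest is $O(\theta)$. Fix a small $\theta$.

Now approximate $z_0$ by continuous profiles $z\ge0$, so that $z\to z_0$ and $z^\alpha\to z_0^\alpha$ in $L^1(\sigma)$, and $z\to z_0$ almost everywhere for the measure defining $\int b\,d\lambda$. This is approximation in the $L^1$-space of a single measure, followed by passage to a subsequence. Approximate the swap in $L^1$ for the measure given by $1_{H\times K}+1_{H'\times K'}$. Approximate the first term in $L^1(\sigma)$, and truncate the approximation at $\pm C_1\eps z$ to obtain $y$. The remainder $u$ in \eqref{eq:scheme} tends to zero in $L^1(\sigma)$. So $\int e\,d\lambda$ becomes as small as we wish, while $\int b\,d\lambda$ stays bounded below by Fatou's lemma. This proves the claim.

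By compactness of $\mathcal M$, we may add to $z$ a small positive multiple of $w_{\id}\otimes w_{\id}$, put the resulting differences into $u$, and retain \eqref{eq:good}.

\emph{Step 3: from profiles to words.} Extend each $g\in F$ to a word $x\in X$, and put $\pi_g=\int_0^1\delta_{(t,S^{\lfloor|g|t\rfloor}x)}\,dt$. As $|g|\to\infty$, all limit points of $(\pi_g,g,g^{-1})$ in $\mathcal P([0,1])\times\bar F\times\bar F$ consist of a path and two ends. Extend the finitely many functions making up the scheme continuously to this compact space, preserving the inequalities. Make them vanish near the ends where they are required to vanish. Define
\[
\Phi_\infty(\rho)=\sum_{H,K}\ \sum_{|g|\ge N_0}|g|^{\eps-2}\,z(\pi_g;g,H;g^{-1},K)\bigl(1-e^{-\rho(H\times gK)}\bigr).
\]
For large $N_0$, each set $H\times gK$ with a non-zero coefficient is a compact open set of lines. These lines contain $[1,g]$ apart from boundedly many edges at its ends, and membership is decided by boundedly many further edges. So the terms with $|g|=N$ contribute $O(N^{\eps-2}|\nu|)$ to $\partial_\nu\Phi_\infty$, which gives the required convergence. The multiple of $w_{\id}\otimes w_{\id}$ gives (1).

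Form the same sums for the other terms of \eqref{eq:scheme}. A swap gives differences between the terms for $U=H\times gK$ and $U'=H'\times gK'$. We put these in the form \eqref{eq:Xi} by comparing both sets with $U\cup U'$, using the parameter $\theta_i$. For all other terms we take $U_j=\emptyset$ and $\theta_j=1$.

If $|g|\to\infty$ and $\pi_g\to\pi$, then bounded cancellation gives $\pi_{\alpha g}\to\alpha\cdot\pi$ and $|\alpha g|/|g|\to|\alpha\pi|$. Changing representatives of orbits multiplies $g$ on both sides by fixed elements. Hence $\Phi_\infty-\Phi_\infty\circ\alpha$ is the sum associated with the right side of \eqref{eq:scheme}, up to finitely many terms and up to coefficients $o(|g|^{\eps-2})$ on finitely many families $H\times gK$. The term $y$ contributes at most $C_1\eps\,\partial_\nu\Phi_\infty$ to $\Err$. Let $\Err_{j_0}$ be the contribution of all the other terms with $|g|\ge2^{j_0-2}$. It remains to show that $\Err_{j_0}\le\eps\,\partial_\nu\Phi_\infty$ for large $j_0$.

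\emph{Step 4: the estimate.} Fix $\nu\ne0$ and $\rho$. For $x\in X$ put
\[
a_j(x)=\exp\bigl(-\rho(x_{-2^j}\cdots x_{2^j})\bigr),\qquad\pi^{x,j}=\int_\R\delta_{(t,S^{\lfloor2^jt\rfloor}x)}\,dt.
\]
Let $\mathfrak m$ be the finite non-zero measure on $\mathcal P(\R)$ given by
\[
\int\phi\,d\mathfrak m=\sum_{j\ge j_0}2^{-j(1-\eps)}\int_X\phi(\pi^{x,j})\,a_j(x)\,d\nu(x).
\]
Extend $e$ and $b$ continuously to $\mathcal P(\R)$. We claim that, as $j_0\to\infty$ and uniformly in $\nu,\rho$,
\begin{equation}\label{eq:two}
\Err_{j_0}(\nu,\rho)\le\int(e+o(1))\,d\mathfrak m,\qquad\partial_\nu\Phi_\infty(\rho)\ge\int(b-o(1))\,d\mathfrak m.
\end{equation}

To see this, say that a translate $h(H\times gK)$ containing $x$ starts and ends at the positions on $x$ nearest to $h$ and $hg$. Then $\nu(H\times gK)$ is the $\nu$-integral of the number of translates which contain $x$ and start at any prescribed position. The same holds for the unions and differences arising from swaps.

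For the first inequality, group the terms with $2^{j-2}\le|g|<2^{j-1}$, and average the starting position over $[0,2^{j-2})$. Every set which occurs in an exponent then contains the cylinder of $x_{-2^j}\cdots x_{2^j}$. So its exponential is at most $a_j(x)$. What remains is a sum over pairs of positions, whose terms depend continuously on the word near the two positions and on the empirical measure between them. If $\pi^{x,j}\to\pi$, this sum divided by $2^{-j(1-\eps)}$ converges to the corresponding part of $e(\pi)$. Compactness makes the error uniform.

For the second inequality, consider the translates containing $x$ which start before $-2^{j+1}$ and end after $2^{j+1}$. They are contained in the same cylinder, so their exponentials are at least $a_j(x)$. In the sum approximating $\int b\,d\mathfrak m$, such a translate has the factor $\frac12\,2^{j(1+\eps)}|g|^{-4}$ in place of $|g|^{\eps-2}$. For given $g$ there are at most $|g|$ starting positions, and $2^j\le|g|$. Since
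\[
\sum_{2^j\le|g|}|g|\cdot\tfrac12\,2^{j(1+\eps)}|g|^{-4}\le|g|^{\eps-2},
\]
this proves \eqref{eq:two}.

Finally, $a_j(x)\le a_{j+k}(S^{2^js}x)$ for integers $|s|<2^k$. The map $(x,j)\mapsto(S^{2^js}x,j+k)$ is injective, and $\nu$ is shift-invariant. So $\mathfrak m$ satisfies \eqref{eq:zoom}. Consequently, whatever the choices of $\nu$ and $\rho$, all limit points of the normalized measures $\mathfrak m$ as $j_0\to\infty$ belong to $\mathcal M$. By \eqref{eq:good} and \eqref{eq:two}, $\Err_{j_0}\le\eps\,\partial_\nu\Phi_\infty$ for all $\nu,\rho$ once $j_0$ is large.
\end{proof}

The function $\Phi_\infty$ stays bounded on the multiples of a periodic current. We deal with these currents by adding a small linear term.

\begin{proof}[Proof of Proposition \ref{prop:P}]
We take $\Phi=cL+s\Phi_J$, where $\Phi_J$ is a finite partial sum of $\Phi_\infty$. We choose $s$, $L$, $c$ and $J$ in this order, so that for $\alpha\in\cA$ the function $\Xi=\Phi-\Phi\circ\alpha$ has accumulated error at most $C\eps e^{\Phi/6}$.

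The finitely many exceptional terms in Lemma \ref{lem:levy}(2) have bounded accumulated error. Choose $s$ so that, multiplied by $s$, it is at most $\eps$.

Let $l$ be large. Choose an integer $l'$ with $l\le l'\le Cl$, such that $\cA$ maps lines of period at most $l$ to lines of period at most $l'$. With $\operatorname{per}$ denoting the least period of a word, put
\[
L(\nu)=\int_X\frac{d\nu(x)}{\min\bigl(\operatorname{per}(x_1\cdots x_{2l'}),\,l'\bigr)}.
\]
Then $|\nu|/l'\le L(\nu)\le|\nu|$, and $L$ equals $1$ on the counting measure of every periodic orbit of period at most $l'$. Let $O$ be the set of $x$ with $\operatorname{per}(x_1\cdots x_{3l})>l$. If $\nu(O)=0$, then $\nu$ is supported on orbits of period at most $l$, so $L(\alpha\nu)=L(\nu)$. By compactness there is $A_l$ with
\[
|L(\alpha\nu)-L(\nu)|\le\min\bigl(\eps L(\nu)+A_l\nu(O),\ ClL(\nu)\bigr).
\]

By the Morse--Hedlund theorem, each $x\in O$ has more than $k$ subwords of each length $k\le l$. By compactness these occur within a window of fixed size. So there is $R$ such that $\rho(O)\ge R$ forces $\rho(W)\ge1$ for at least $k$ words $W$ of each length $k\le l$. Suppose that $\Phi_J$ includes the cylinders of length at most $l$ from Lemma \ref{lem:levy}(1). Then $\rho(O)\ge R$ implies $\Phi(\rho)\ge sc_1l^\eps$, where $c_1>0$ is independent of large $l$. Choose $l$ so large that $Clu\le\eps e^{u/6}$ for all $u\ge sc_1l^\eps$, and then choose $c$ with $cA_lR\le\eps$. The accumulated error of $\Delta=c(L-L\circ\alpha)$ is now at most $\eps\Phi+\eps$ while $\rho(O)<R$, and at most $Cl\Phi\le\eps e^{\Phi/6}$ afterwards.

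Finally choose $J$ so large that the derivatives of $s(\Phi_\infty-\Phi_J)$, and of its compositions with $\cA$, are at most $\eps cL$. Then $s\,\partial_\nu\Phi_\infty\le\partial_\nu\Phi$. By Lemma \ref{lem:levy}(2), all remaining terms of $\Xi$, including the two tails, have accumulated error at most $C\eps\Phi$. This gives the desired bound.

Lemma \ref{lem:hankel}, applied to $\Phi/2$, yields $\|\Xi e^{-\Phi/2}\|_*\le C\eps$. Hence
\[
e^{-(\Phi+\Phi\circ\alpha)/2}-e^{-\Phi}=\int_0^{1/2}\Xi e^{-\Phi/2}\,e^{-(1/2-u)\Phi-u\Phi\circ\alpha}\,du
\]
has norm at most $C\eps$. Apply this also to $\alpha^{-1}$ and compose with $\alpha$. It follows that $\|e^{-\Phi\circ\alpha}-e^{-\Phi}\|_*\le C\eps$.

By \eqref{eq:poisson}, $e^{-\Phi}$ is the Laplace transform of a random strictly positive linear functional. Conditioning on a large bound for the finitely many Poisson variables changes it arbitrarily little in $\|\cdot\|_*$. Replacing $\rho$ by $\rho+\bar\rho$ does not increase this norm and commutes with $\Aut(F)$. After this replacement the functionals come from local functions. Since $C$ is independent of $\eps$, the proposition follows.
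\end{proof}

This completes the proof of Theorem \ref{thm:inv}, and by Proposition \ref{prop:reduce} that of Theorem \ref{thm:main}.

\section{Examples}\label{sec:ex}

\subsection{Iterated extensions}

\begin{corollary}\label{cor:poly}
Let $1=N_0\subset N_1\subset\dots\subset N_k=G$ be normal subgroups of $G$ such that each $N_i/N_{i-1}$ is finitely generated and virtually free. Then $\Lambda(G)=1$. In particular, $\Lambda(F_n\rtimes F_m)=1$ for all finite $n,m$ and every action.
\end{corollary}

\begin{proof}
Theorem \ref{thm:main} gives $\Lambda(G/N_{i-1})\le\Lambda(G/N_i)$ for each $i$.
\end{proof}

For these groups, $C_r^*(G)$ has the completely contractive approximation property, and the group von Neumann algebra has its weak* version \cite[Section 12.3]{BO}. Normality in $G$ cannot be weakened to subnormality, as the series $\Z\subset\Z^2\subset\Z^2\rtimes SL(2,\Z)$ shows.

\subsection{Braid groups and related groups}

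\begin{corollary}
The following groups have Cowling--Haagerup constant $1$:
\begin{enumerate}
\item fundamental groups of complements of fibre-type hyperplane arrangements;
\item all braid groups, and the Artin groups of types $B_n$ and $D_n$;
\item mapping class groups of spheres and tori with finitely many punctures.
\end{enumerate}
\end{corollary}

\begin{proof}
The groups in (1) are iterated semidirect products of finitely generated free groups, with a series as in Corollary \ref{cor:poly} \cite{FR}. They include the pure braid groups, and $\Lambda$ is unchanged on passing to subgroups of finite index. The Artin groups of types $B_n$ and $D_n$ are semidirect products of a finitely generated free normal subgroup with a braid group \cite{CP}. For (3), apply Theorem \ref{thm:main} repeatedly to the Birman exact sequence for the pure mapping class group \cite{FM}. The last quotient is trivial or $SL(2,\Z)$.
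\end{proof}

\subsection{Automorphism groups of free groups}

Taking $N$ to be the group of inner automorphisms gives the following.

\begin{corollary}
$\Lambda(\Aut(F_n))\le\Lambda(\Out(F_n))$ for every finite $n$.
\end{corollary}

We do not know whether $\Out(F_n)$ is weakly amenable for $n\ge3$, or whether Theorem \ref{thm:main} holds for free kernels of infinite rank.

\end{document}
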